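\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\numberwithin{equation}{section}

\title{Homogeneous Solutions of the Biharmonic Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find all homogeneous solutions of the biharmonic obstacle problem
\[
 u\ge0,\quad \Delta^2u\ge0\quad\text{in } \R^n,\qquad
 \Delta^2u=0\quad\text{in }\{u>0\},
\]
in every dimension $n\ge2$. The only possible degrees are $2$, $5/2$
and $3$. Apart from quadratic forms, every such solution depends on
at most two variables and is given by an explicit formula. For the
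biharmonic problem with a thin obstacle we show that $5/2$ is the only
degree strictly between $2$ and $3$.
\medskip

\noindent{\it Keywords:} Biharmonic obstacle problem, blow-up,
homogeneous solution.

\noindent 2020 Mathematics Subject Classification: 35R35, 35J86,
31B30, 35B53.
\end{abstract}

\section{Introduction}\label{sec1}

In every dimension, the homogeneous solutions of the classical
obstacle problem
\[
 u\ge0,\qquad \Delta u=\chi_{\{u>0\}}
\]
are quadratic forms or, up to rotation, the function
$\frac12(x_1)_+^2$. The reason is that the maximum principle forces
them to be convex \cite{C}. In other free boundary problems new cones
appear as the dimension grows. For example, the one-phase Bernoulli
problem has a nonflat minimizing cone in $\R^7$ \cite{DJ}.

Here we consider the fourth order problem
\begin{equation}\label{obst}
 u\ge\varphi,\quad \Delta^2u\ge0\quad\text{in }\Omega\subset\R^n,
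 \qquad \Delta^2u=0\quad\text{in }\{u>\varphi\},
\end{equation}
for which there is no maximum principle. A solution is a continuous
function satisfying \eqref{obst} in the sense of distributions. When
$\varphi\in C^2(\overline\Omega)$, minimizers of $\int(\Delta u)^2$
under the constraint $u\ge\varphi$ are solutions \cite{CF,F2}. Blowing
up at a contact point leads to
\begin{equation}\label{zero}
 u\ge0,\quad \Delta^2u\ge0\quad\text{in }\R^n,
 \qquad \Delta^2u=0\quad\text{in }\{u>0\}.
\end{equation}

Aleksanyan \cite{A} lists the characterization of blow-ups among the
important open problems for \eqref{obst}; see also the survey
\cite{DH}. The basic question in this direction is which solutions of
\eqref{zero} are homogeneous. The equation does not prescribe the
degree, because positive multiples of solutions are again solutions.
For $n=2$ the question concerns an ordinary differential equation. For
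$n\ge3$ it is a free boundary problem on the sphere, and to our
knowledge neither the solutions nor their possible degrees have been
determined.

In polar coordinates $x_1=r\cos\theta$, $x_2=r\sin\theta$,
$|\theta|\le\pi$, let
\begin{equation}\label{U}
 U(x_1,x_2)=r^{5/2}\Bigl(\cos\frac\theta2-\frac15\cos\frac{5\theta}2\Bigr).
\end{equation}
Our main result is the following.

\begin{thm}\label{thm1}
Let $n\ge2$ and let $u\not\equiv0$ be homogeneous of degree
$\gamma>0$ in $\R^n$. Then $u$ is a solution of \eqref{zero} if and
only if, after an orthogonal change of coordinates, one of the
following holds:
\begin{itemize}
\item[(i)] $\gamma=2$ and $u$ is a nonnegative quadratic form;
\item[(ii)] $\gamma=5/2$ and $u=c\,U(x_1,x_2)$ with $c>0$;
\item[(iii)] $\gamma=3$ and $u=c_+(x_1)_+^3+c_-(-x_1)_+^3$ with
$c_+,c_-\ge0$.
\end{itemize}
\end{thm}

Thus there is no critical dimension, and the contact set of a nonzero
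homogeneous solution is a linear subspace, half of a hyperplane, or a
half-space. Theorem \ref{thm1} identifies the blow-up at any contact
point where the rescaled solutions converge, whatever normalization is
used.

\begin{cor}\label{cor1}
Let $u$ solve \eqref{obst} with $\varphi\in C^4(\Omega)$, and let
$u(z)=\varphi(z)$. Suppose that, for some function
$\rho\colon(0,1)\to(0,\infty)$,
\begin{equation}\label{blow}
 \frac{(u-\varphi)(z+rx)}{\rho(r)}\to u_0(x)\not\equiv0
 \quad\text{as } r\to0^+,
\end{equation}
locally uniformly in $\R^n$. If $\Delta^2\varphi\equiv0$, or if
$r^4=o(\rho(r))$, then $u_0$ is one of the functions in Theorem
\ref{thm1}.
\end{cor}

We do not prove that limits along \emph{subsequences} in \eqref{blow}
are homogeneous, and we know of no monotonicity formula that would
imply this. So Theorem \ref{thm1} settles the classification of cones,
but not the whole of the blow-up problem mentioned in \cite{A}.

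Our method also applies when the constraint is imposed only on the
hyperplane $\Pi=\{x_n=0\}$. Minimizers for this thin obstacle problem
are locally $C^{1,1}$ by a theorem of Schild \cite{S1}.

\begin{thm}\label{thm2}
Let $n\ge2$, and let $u\in C^{1,1}_\loc(\R^n)$, $u\not\equiv0$, be
homogeneous of degree $\gamma\in(2,3)$. Suppose
\[
 u\ge0\ \text{ on }\Pi,\qquad \Delta^2u\ge0\ \text{ in }\R^n,\qquad
 \supp\Delta^2u\subset\Pi\cap\{u=0\}.
\]
Then $\gamma=5/2$ and $u=c\,U(e\cdot x,x_n)$ for some $c>0$ and some
unit vector $e\in\Pi$.
\end{thm}

This is the fourth order counterpart of the theorem of
Athanasopoulos, Caffarelli and Salsa \cite{ACS} that $3/2$ is the only
degree between $1$ and $2$ in the Signorini problem.

Theorem \ref{thm2} and the range $2<\gamma<3$ of Theorem \ref{thm1}
both follow from the next result, in which $u$ may change sign. The
Hessian in \eqref{H} exists at every point by Theorem \ref{thm31}.

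\begin{thm}\label{thm3}
Let $n\ge2$, and let $u\in C^{1,1}_\loc(\R^n)$, $u\not\equiv0$, be
homogeneous of degree $\gamma\in(2,3)$. Suppose $\Delta^2u\ge0$ and
\begin{equation}\label{H}
 u=0,\quad\nabla u=0,\quad D^2u\ge0\qquad\text{on }\supp\Delta^2u .
\end{equation}
Then $u$ is as in case {\rm(ii)} of Theorem \ref{thm1}.
\end{thm}

A preliminary step uses an idea from the work of Ghergu, Moradifam and
Taliaferro \cite{GMT} on nonnegative solutions of polyharmonic
inequalities. The idea is that averaging turns a lower bound for $u$
into weighted integrability of $\Delta^mu$, and that $u$ can then be
represented with a Taylor remainder of the fundamental solution as
kernel. (They credit this choice of kernel to \cite{FKM}.) In Section
\ref{sec3} we use such a formula to give $D^2u$ a value at every point
of the support of the singular measure $\Delta^2u$.

Our auxiliary functions resemble a quantity in
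\cite[Theorem 1.4]{GMT}, which transports
one-sided information about $\Delta u$ by Kelvin transforms. For
$m=2$ this produces the quantity $\Delta(|x|^{-2}u)$. To see the resemblance, let the
center of inversion vary. For every $p\in\R^n$,
\begin{equation}\label{kelvin}
 Y^p:=|x-p|^4\Delta\bigl(|x-p|^{-2}u\bigr)
 =|x-p|^2\Delta u-4(x-p)\cdot\nabla u+(8-2n)u
\end{equation}
satisfies $\Delta Y^p=|x-p|^2\Delta^2u$. The derivative of
$-\frac12Y^p$ with respect to $p$ at $p=0$, in the direction $b$, is
\begin{equation}\label{vb}
 v^b=(b\cdot x)\Delta u-2\,b\cdot\nabla u,\qquad\text{and}\qquad
 \Delta v^b=(b\cdot x)\Delta^2u .
\end{equation}
For $\gamma<3$, the $n$ functions $v^b$ and the $n$ first derivatives
of $u$ span a space on which a certain quadratic form on the sphere
is nonpositive. This form has index $n+1$, so there are at least $n-1$
linear relations, and these make $u$ two-dimensional. For
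$\gamma\ge3$ we test a spectral inequality with the second derivatives
of $u$.

Testing a quadratic form with derivatives of a solution is familiar
from the study of stable cones \cite{JS,Si}. Combinations such as
\eqref{kelvin} and \eqref{vb} are classical for biharmonic functions;
see \cite{ACL}.

The regularity theory for \eqref{obst} began with Frehse
\cite{F1,F2}, who proved that minimizers are locally in $H^3$ and
$C^{1,1}$. Caffarelli and Friedman \cite{CF} introduced potential
theory into the problem and proved $C^2$ regularity in the plane.
Aleksanyan \cite{A} showed that the free boundary is $C^{1,\alpha}$
when $u$ is close to $\frac16(x_1)_+^3$ and $\{u>0\}$ is an NTA domain.
She also gave a planar example that is $C^{2,1/2}$ and no better,
which is the behavior of \eqref{U}. For the thin problem see
\cite{S1,S2}.

\section{Preliminary results}\label{sec2}

From now on we assume $n\ge3$. The case $n=2$ of each result in
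Section \ref{sec1} follows by adding a variable on which nothing
depends (in Theorem \ref{thm2}, a variable along $\Pi$).

Let $S$ be the unit sphere in $\R^n$, and put
\[
 \kappa=\frac1{(n-2)|S|},\qquad \lambda(d)=d(d+n-2).
\]
We write $f_a=a\cdot\nabla f$ for $a\in\R^n$, and $f_j=f_{e_j}$. A
homogeneous function is identified with its restriction to $S$. The
symbols $\nabla$ and $\Delta$ always refer to $\R^n$, and $\nabla_S$
and $\Delta_S$ to the sphere. For $f,g\in H^1(S)$ let
\[
 Q_d(f,g)=\int_S\bigl(\nabla_Sf\cdot\nabla_Sg-\lambda(d)fg\bigr),
 \qquad Q_d(f)=Q_d(f,f).
\]
If $f$ is homogeneous of degree $d$, then
$\Delta f=|x|^{d-2}(\Delta_S+\lambda(d))f$. Hence
\begin{equation}\label{Q}
 Q_d(f,g)=-\int_Sg\,\Delta f\qquad\text{if also } f\in H^2(S).
\end{equation}
We often use the fact that an entire harmonic function which is
homogeneous of noninteger degree vanishes identically.

This section contains three lemmas. The first is known for minimizers
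\cite{CF,F2}. We give the short averaging proof because we need it for
all continuous solutions.

\begin{lem}\label{lem21}
If $u$ solves \eqref{obst} with $\varphi\in C^2(\Omega)$, then
$\Delta u\in L^\infty_\loc(\Omega)$.
\end{lem}

\begin{proof}
Let $\mu=\Delta^2u$, let $B$ be an open ball with
$\overline B\subset\Omega$, and set
\begin{equation}\label{N}
 N(x)=\int_B|x-y|^{2-n}\,d\mu(y).
\end{equation}
Then $N$ is lower semicontinuous, and
\begin{equation}\label{DeltaN}
 \Delta u=H-\kappa N\quad\text{a.e. in }B,
\end{equation}
where $H$ is harmonic in $B$. Let $z\in B\cap\supp\mu$, so that
$u(z)=\varphi(z)$. If $\kappa N(z)>H(z)-\Delta\varphi(z)$, then
$\Delta(u-\varphi)\le-c<0$ a.e.\ near $z$. The average of $u-\varphi$
over small spheres centered at $z$ is then negative, which is
impossible. So $\kappa N\le H-\Delta\varphi$ on $B\cap\supp\mu$.

Now let $B'\subset B$ be a closed ball that meets $\supp\mu$, and
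define $N'$ by \eqref{N} with $B'$ in place of $B$. We have just shown
that $N'\le M$ on $B'\cap\supp\mu$ for some constant $M$. Given $x$,
let $z$ be a point of $B'\cap\supp\mu$ nearest to $x$. Then
$|z-y|\le2|x-y|$ for all $y\in B'\cap\supp\mu$, and therefore
$N'(x)\le2^{n-2}M$. Since $N-N'$ is harmonic in the interior of $B'$,
the lemma follows from \eqref{DeltaN}.
\end{proof}

\begin{lem}\label{lem22}
If $f$ is homogeneous of degree $d$ and $f\in H^2(S)$, then
\[
 \sum_{j=1}^nQ_{d-1}(f_j)=\int_S(\Delta f)^2-d(2d+n-4)\int_Sf\Delta f .
\]
\end{lem}

\begin{proof}
By density we may take $f$ smooth on $S$. The function $F=\Delta f$ is
homogeneous of degree $d-2$, so \eqref{Q} gives
\[
 \sum_jQ_{d-1}(f_j)=-\int_S\nabla f\cdot\nabla F
 =-\int_S\nabla_Sf\cdot\nabla_SF-d(d-2)\int_SfF .
\]
By \eqref{Q} again,
$\int_S\nabla_Sf\cdot\nabla_SF=\lambda(d)\int_SfF-\int_SF^2$.
\end{proof}

\begin{lem}\label{lem23}
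Let $\nu\ge0$ be a measure on $S$ which belongs to $H^{-1}(S)$. Then
the identity map on $C^\infty(S)$ extends to a bounded linear map
$T\colon H^1(S)\to L^1(\nu)$, and $T|g|=|Tg|$. If every point of $S$
is a Lebesgue point of $g$, then $Tg$ is given $\nu$-a.e.\ by the
Lebesgue values of $g$.
\end{lem}

\begin{proof}
The inequality $\int g\,d\nu\le C\|g\|_{H^1}$ extends from smooth to
Lipschitz functions by mollification. Applying it to $|g|$, we get
$\int|g|\,d\nu\le C\|g\|_{H^1}$ for Lipschitz $g$. This defines $T$.
The identity $T|g|=|Tg|$ holds for Lipschitz $g$, and hence for all
$g$, because $g\mapsto|g|$ is continuous on $H^1(S)$. Finally, the
mollifications of $g$ converge to $g$ in $H^1(S)$, and they converge
to the Lebesgue value at each Lebesgue point.
\end{proof}

In integrals with respect to $\nu$ we write $g$ for $Tg$.

\section{Representation formula}\label{sec3}

Let $\Phi$ be a radial function with
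$\nabla\Phi(x)=-\frac\kappa2|x|^{2-n}x$. Then
$\Delta\Phi=-\kappa|x|^{2-n}$, so $\Delta^2\Phi=\delta$. Also
\begin{equation}\label{Phi}
 |D^2\Phi(x)|\le C|x|^{2-n},\qquad|D^3\Phi(x)|\le C|x|^{1-n}.
\end{equation}
For $y\ne0$ and $x\ne y$, define the Taylor remainder
\[
 \Psi(x,y)=\Phi(x-y)-\sum_{|\beta|\le2}\frac{x^\beta}{\beta!}D^\beta\Phi(-y).
\]
The following theorem is modeled on \cite[Theorem 3.1]{GMT}, except
that we expand in $x$ rather than in $y$.

\begin{thm}\label{thm31}
Suppose $u\in C(\Omega)$, $\mu=\Delta^2u\ge0$, and
$\Delta u\in L^\infty_\loc(\Omega)$. Then
$u\in C^{1,1}_\loc(\Omega)\cap H^3_\loc(\Omega)$. If $B$ is an open
ball with $\overline B\subset\Omega$ and $z\in B$, then
\begin{equation}\label{rep}
 u(z+x)=h(x)+\int_B\Psi(x,y-z)\,d\mu(y)\quad\text{for a.e. }x\in B-z,
\end{equation}
where $h$ is biharmonic in $B-z$. Moreover, $z$ is a Lebesgue point of
$D^2u$, with value $A=D^2h(0)$, and
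\begin{equation}\label{taylor}
 \frac{u(z+rx)-u(z)-r\nabla u(z)\cdot x}{r^2}\to\frac12\,x\cdot Ax
 \quad\text{in }C^1_\loc(\R^n)\text{ as }r\to0^+ .
\end{equation}
\end{thm}

\begin{proof}
Let $N$ be given by \eqref{N}. By \eqref{DeltaN} and lower
semicontinuity, $N$ is locally bounded in $B$. In particular
\begin{equation}\label{weight}
 \int_B|y-z|^{2-n}\,d\mu(y)<\infty\quad\text{and}\quad\mu(\{z\})=0 .
\end{equation}
In $B$, the function $u$ is the sum of $\int_B\Phi(\cdot-y)\,d\mu(y)$
and a biharmonic function. By \eqref{Phi}, its distributional Hessian
is therefore locally bounded, so $u\in C^{1,1}_\loc$. Since $\Delta u$
is locally bounded and subharmonic, it belongs to $H^1_\loc$ by
Caccioppoli's inequality. Hence $u\in H^3_\loc$.

On bounded sets, $|D^\beta\Phi(y)|\le C|y|^{2-n}$ for $|\beta|\le2$.
So by \eqref{weight} the Taylor terms in $\Psi(x,y-z)$ are
$\mu$-integrable over $B$. Their integral is a polynomial in $x$ of
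degree at most two, which we absorb into $h$. This proves \eqref{rep}.

Next, $D_x^2\Psi(x,y)=D^2\Phi(x-y)-D^2\Phi(-y)$, and we claim that
\begin{equation}\label{Psi}
 r^{-n}\int_{|x|<r}|D_x^2\Psi(x,y)|\,dx
 \le C|y|^{2-n}\min\Bigl\{1,\frac r{|y|}\Bigr\}.
\end{equation}
If $|y|\ge2r$, this follows from \eqref{Phi} and the mean value
theorem. If $|y|<2r$, the left side is at most
$C(r^{2-n}+|y|^{2-n})\le C|y|^{2-n}$. This proves the claim.

By \eqref{rep}, \eqref{weight}, \eqref{Psi} and dominated convergence,
\[
 r^{-n}\int_{|x|<r}|D^2u(z+x)-A|\,dx\to0\quad\text{as }r\to0^+ .
\]
The functions on the left side of \eqref{taylor} vanish at the origin
together with their gradients. They are locally bounded in $C^{1,1}$,
and their Hessians converge to $A$ in $L^1_\loc$. Now \eqref{taylor}
follows from the Arzel\`a--Ascoli theorem.
\end{proof}

From now on $D^2u(z)$ denotes the matrix $A$ of Theorem \ref{thm31},
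and
\[
 w=\Delta u
\]
denotes its trace. Both are defined at every point. By \eqref{taylor},
$\nabla u=0$ and $D^2u\ge0$ at each local minimum of $u$. Hence, by
Lemma \ref{lem21},
\begin{equation}\label{solH}
 \text{every solution of \eqref{zero} belongs to $C^{1,1}_\loc$ and
 satisfies \eqref{H}.}
\end{equation}

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{sec4}

Throughout this section, $u\in C^{1,1}_\loc(\R^n)$ is homogeneous of
degree $\gamma=2+\alpha$, where $\alpha>0$, and $\mu=\Delta^2u\ge0$.
By Theorem \ref{thm31} and homogeneity, $u\in H^3(S)$, and every point
of $S$ is a Lebesgue point of $D^2u|_S$. In polar coordinates
\[
 d\mu=r^{\alpha+n-3}\,dr\,d\nu,\qquad\text{where }
 \nu=(\Delta_S+\lambda(\alpha))w\ge0 .
\]
Since $w\in H^1(S)$, Lemma \ref{lem23} applies to $\nu$. The function
$v^b=(b\cdot x)w-2u_b$ of \eqref{vb} is homogeneous of degree
$\alpha+1$, and $\Delta v^b=(b\cdot x)\mu$. Thus, for all
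$g\in H^1(S)$,
\begin{align}
 Q_\alpha(w,g)&=-\int g\,d\nu,\label{eqw}\\
 Q_{\alpha+1}(v^b,g)&=-\int(b\cdot x)\,g\,d\nu.\label{eqv}
\end{align}

The next lemma is an exact form, for homogeneous functions, of the
inequality $\int\Delta u_a\,\Delta(\zeta u_a)\le0$ for $\zeta\ge0$,
which appears in \cite[Section 2]{A}.

\begin{lem}\label{lem41}
Suppose \eqref{H} holds, and let $k=2\alpha+n-2$. Then for every
$a\in\R^n$,
\begin{equation}\label{key}
 2k\int_Su_aw_a=\int_Sw_a^2+\int u_{aa}\,d\nu .
\end{equation}
Both terms on the right side are nonnegative.
\end{lem}

\begin{proof}
Let $f$ be homogeneous of degree $\alpha+1$ and smooth on $S$. Choose
$\zeta\in C_0^\infty(0,\infty)$ with $\int\zeta(r)r^{k-1}dr=1$. Then
\[
 \int\zeta'r^k\,dr=-k,\qquad\int\zeta''r^{k+1}\,dr=k(k+1).
\]
Regard $\zeta$ as a radial function. Since $\Delta w=\mu$, we have
\[
 \int_{\R^n}w_a\,\Delta(\zeta f)\,dx=-\int(\zeta f)_a\,d\mu .
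\]
Here
\[
 \Delta(\zeta f)=\zeta\Delta f+\Bigl(\zeta''+\frac{k+3}r\zeta'\Bigr)f,
 \qquad(\zeta f)_a=\zeta f_a+\zeta'\,\frac{a\cdot x}r\,f .
\]
Carrying out the integration in $r$, we obtain
\[
 \int_Sw_a\Delta f-2k\int_Sw_af=-\int f_a\,d\nu+k\int(a\cdot x)f\,d\nu .
\]
Now let $f\to u_a$ in $H^2(S)$. Then $\Delta f\to w_a$ in $L^2(S)$. By
Lemma \ref{lem23}, $f_a\to u_{aa}$ and $f\to u_a$ in $L^1(\nu)$. By
\eqref{H}, $u_a=0$ and $u_{aa}\ge0$ on $\supp\nu$. The lemma follows.
\end{proof}

\begin{lem}\label{lem42}
If $v^b\equiv0$ for some $b\ne0$, then
\[
 u_b(z)=0\quad\text{and}\quad 2D^2u(z)\,b=w(z)\,b
 \qquad\text{whenever } b\cdot z=0 .
\]
\end{lem}

\begin{proof}
We have $2u_b=(b\cdot x)w$ with $w$ locally bounded, so $u_b(z)=0$.
Also
\[
 2r^{-1}u_b(z+rx)=(b\cdot x)\,w(z+rx).
\]
By Theorem \ref{thm31}, as $r\to0^+$ the left side tends to
$2x\cdot D^2u(z)b$, and the right side tends to $(b\cdot x)w(z)$ in
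$L^1_\loc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Here $0<\alpha<1$. If $w$ were harmonic in $\R^n$, then $w$, and hence
$u$, would vanish, because their degrees are not integers. Subspaces
of codimension two are removable for locally bounded harmonic
functions. Therefore
\begin{equation}\label{polar}
 \supp\mu\text{ is not contained in a subspace of dimension }n-2 .
\end{equation}
Consider the linear spaces
\[
 \mathcal A=\{a\in\R^n: u_a\equiv0\},\qquad
 \mathcal B=\{b\in\R^n:v^b\equiv0\}.
\]

\noindent{\bf Step 1.} We show that
\begin{equation}\label{count}
 \dim\mathcal A+\dim\mathcal B\ge n-1 .
\end{equation}
Let $a,b\in\R^n$. By \eqref{Q}, \eqref{eqv} and \eqref{H},
\[
 Q_{\alpha+1}(u_a)=-\int_Su_aw_a,\qquad Q_{\alpha+1}(v^b,u_a)=0,\qquad
 Q_{\alpha+1}(v^b)=-\int(b\cdot x)^2w\,d\nu .
\]
Since $w\ge0$ on $\supp\nu$, Lemma \ref{lem41} gives
\begin{equation}\label{neg}
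 Q_{\alpha+1}(u_a+v^b)\le-\frac1{2k}\int_Sw_a^2 .
\end{equation}

The pairs $(a,b)$ for which $g=u_a+v^b$ is orthogonal in $L^2(S)$ to
the functions $1,x_1,\dots,x_n$ form a subspace of $\R^{2n}$ of
dimension at least $2n-(n+1)=n-1$. For such a pair, $g$ involves only
spherical harmonics of degree two or more. Hence
\[
 Q_{\alpha+1}(g)\ge\bigl(\lambda(2)-\lambda(\alpha+1)\bigr)\int_Sg^2,
\]
and $\lambda(2)>\lambda(\alpha+1)$ because $\alpha<1$. Comparing with
\eqref{neg}, we find that $g=0$ and $w_a=0$. Thus $u_a$ is an entire
harmonic function which is homogeneous of the noninteger degree
$\alpha+1$, so $u_a\equiv0$. Then $v^b=g-u_a\equiv0$ as well. The
subspace is therefore contained in $\mathcal A\times\mathcal B$, which
proves \eqref{count}.
\medskip

\noindent{\bf Step 2.} We reduce to two variables. If
$b\in\mathcal B$, then $(b\cdot x)\mu=\Delta v^b=0$. So
$\supp\mu\subset\mathcal B^\perp$, and $\dim\mathcal B\le1$ by
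\eqref{polar}.

Suppose $\dim\mathcal A\ge n-1$. After a rotation,
$u=c_\pm|x_1|^\gamma$ for $\pm x_1>0$. By \eqref{H}, $u$ is biharmonic
in any half-space where it does not vanish. As $\gamma$ is not an
integer, this forces $c_\pm=0$, a contradiction.

By \eqref{count} we must therefore have $\dim\mathcal A=n-2$ and
$\dim\mathcal B=1$. The nonempty set
$\supp\mu\subset\mathcal B^\perp$ is invariant under translations in
$\mathcal A$, so $\mathcal A\perp\mathcal B$. Hence we can choose
coordinates in which
\[
 u=u(x_1,x_2),\qquad v^{e_2}\equiv0,\qquad\supp\mu\subset\{x_2=0\}.
\]

\noindent{\bf Step 3.} We identify $u$, working in the
$(x_1,x_2)$-plane. By \eqref{polar} and homogeneity, $\supp\mu$
consists of one or both halves of the $x_1$-axis. On such a half-line
$u=0$, so $u_{11}=0$ there away from the origin. Lemma \ref{lem42}
gives $u_{22}=w/2$ on the axis. Since $w=u_{11}+u_{22}$, it follows
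that $w=0$ on $\supp\mu\setminus\{0\}$.

Write $w=r^\alpha\omega(\theta)$. The function $\omega$ is in $H^1$ of
the circle, hence continuous. It vanishes in the directions of
$\supp\mu$, and it satisfies $\omega''+\alpha^2\omega=0$ elsewhere. If
$\supp\mu$ were the whole axis, then $\sin\pi\alpha\ne0$ would give
$\omega\equiv0$. So $\supp\mu$ is a single half-line, which we may take
to be the negative one, and $\sin2\pi\alpha=0$. Thus $\alpha=1/2$ and
\[
 w=6c\,r^{1/2}\cos\frac\theta2=c\,\Delta U
\]
for some constant $c$. We have $c>0$ because $\mu\ge0$ and $\mu\ne0$.
Finally, $u-cU$ is an entire harmonic function which is homogeneous of
degree $5/2$, so $u=cU$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $x_n\mu=0$, the function $v^{e_n}$ is harmonic in $\R^n$. Its
degree is not an integer, so $v^{e_n}\equiv0$. By Lemma \ref{lem42},
\[
 u_n=0\quad\text{and}\quad D^2u\,e_n=\tfrac12w\,e_n\quad\text{on }\Pi .
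\]
Each $z\in\supp\mu$ is a minimum point of $u|_\Pi$. So at $z$ the
tangential gradient vanishes and the tangential Hessian is
nonnegative. The trace of the tangential Hessian is $w-u_{nn}=w/2$, so
$w(z)\ge0$. Thus \eqref{H} holds, and Theorem \ref{thm3} gives
$u=c\,U(e\cdot x,e'\cdot x)$ for some orthonormal vectors $e,e'$.
Since $\supp\mu\subset\Pi$, we have $e'=\pm e_n$. The theorem follows
because $U$ is even in its second variable.
\end{proof}

\section{Proofs of Theorem \ref{thm1} and Corollary \ref{cor1}}\label{sec5}

It remains to treat the degrees $\gamma\ge3$, and here we need the
sign of $u$ away from $\supp\mu$. In the next two lemmas,
$u\not\equiv0$ is a solution of \eqref{zero} which is homogeneous of
degree $2+\alpha$, where $\alpha>0$. By \eqref{solH}, we can use the
notation and the lemmas of Section \ref{sec4}.

Recall that $w\ge0$ on $\supp\nu$. Let $\cH$ be the space of all
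$g\in H^1(S)$ such that
\[
 g=0\ \text{ a.e. on }S\cap\{u=0\}\qquad\text{and}\qquad
 \int\frac{g^2}w\,d\nu<\infty .
\]
Here $g^2/w$ is understood to be $0$ where $g=w=0$, and $+\infty$ where
$w=0\ne g$. For $f,g\in\cH$ put
\[
 \cE(f,g)=\int_S\nabla_Sf\cdot\nabla_Sg+\int_{\{w>0\}}\frac{fg}w\,d\nu,
 \qquad\cE(g)=\cE(g,g).
\]
By Lemma \ref{lem23}, if $g\in\cH$ then $|g|\in\cH$ and
$\cE(|g|)=\cE(g)$.

The functions $u$, $w$ and $u_{ij}$ all belong to $\cH$. Indeed,
$\nabla u$ is locally Lipschitz and vanishes on $\{u=0\}$, so $D^2u=0$
a.e.\ on that set. Also, \eqref{H} gives $u=0$ and $|u_{ij}|\le w$ on
$\supp\nu$.

\begin{lem}\label{lem51}
For all $g\in\cH$ we have $\cE(g)\ge\lambda(\alpha)\int_Sg^2$.
\end{lem}

\begin{proof}
Every $g\in\cH$ vanishes $\nu$-a.e.\ on $\{w=0\}$, and $u$ vanishes on
$\supp\nu$. So \eqref{eqw} and \eqref{Q} give
\begin{equation}\label{two}
 \cE(w,g)=\lambda(\alpha)\int_Swg,\qquad
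 \cE(u,g)=\lambda(\alpha+2)\int_Sug-\int_Swg .
\end{equation}

Let $\lambda_0$ be the infimum of $\cE(g)$ over all $g\in\cH$ with
$\int_Sg^2=1$. The functional $g\mapsto\int g^2/w\,d\nu$ is convex. By
Lemma \ref{lem23} and Fatou's lemma it is lower semicontinuous on
$H^1(S)$, and hence weakly lower semicontinuous. So the infimum is
attained by some $\phi\in\cH$, and we may take $\phi\ge0$. Then
$\cE(\phi,g)=\lambda_0\int_S\phi g$ for all $g\in\cH$.

Suppose $\lambda_0<\lambda(\alpha)$. The first identity in
\eqref{two}, with $g=\phi$, gives $\int_Sw\phi=0$. The second then
gives $\int_Su\phi=0$. Since $u\ge0$ and $\phi\ge0$, it follows that
$\phi=0$ a.e.\ on $\{u>0\}$. But $\phi=0$ a.e.\ on $\{u=0\}$ by the
definition of $\cH$. This contradicts $\int_S\phi^2=1$.
\end{proof}

\begin{lem}\label{lem52}
For every $a\in\R^n$,
\begin{equation}\label{final}
 0\le\sum_{j=1}^n\Bigl(\cE(u_{aj})-\lambda(\alpha)\int_Su_{aj}^2\Bigr)
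 \le\frac{1-\alpha}2\Bigl(\int_Sw_a^2+\int u_{aa}\,d\nu\Bigr).
\end{equation}
\end{lem}

\begin{proof}
The first inequality is Lemma \ref{lem51}. For the second, apply Lemma
\ref{lem22} with $f=u_a$ and $d=\alpha+1$, and then use \eqref{key}.
This gives
\begin{align*}
 \sum_jQ_\alpha(u_{aj})&=\int_Sw_a^2-(\alpha+1)k\int_Su_aw_a\\
 &=\frac{1-\alpha}2\int_Sw_a^2-\frac{1+\alpha}2\int u_{aa}\,d\nu .
\end{align*}
On $\supp\nu$ the matrix $D^2u$ is nonnegative and has trace $w$, so
\[
 \sum_ju_{aj}^2=a\cdot(D^2u)^2a\le w\,u_{aa}.
\]
Hence $\sum_j\int u_{aj}^2/w\,d\nu\le\int u_{aa}\,d\nu$. Adding this to
the identity above proves \eqref{final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The functions in (i) and (iii) clearly solve \eqref{zero}. For (ii),
note that
\[
 U=\frac45\,r^{5/2}\cos^3\frac\theta2\,\Bigl(5-4\cos^2\frac\theta2\Bigr).
\]
So $U$ is positive off the half-line $\{x_1\le0,\ x_2=0\}$, and it
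vanishes there together with its first and second derivatives. The
function $\Delta U=6r^{1/2}\cos(\theta/2)$ is continuous, nonnegative,
and harmonic where it is positive. Hence it is subharmonic, and $U$
solves \eqref{zero}.

Conversely, let $u\not\equiv0$ be a solution which is homogeneous of
degree $\gamma>0$. The origin is a minimum point of $u$. So by
\eqref{taylor}, $r^{\gamma-2}u(x)=r^{-2}u(rx)$ converges to a
nonnegative quadratic form as $r\to0^+$. Thus $\gamma\ge2$, and (i)
holds if $\gamma=2$. There are three other cases.
\medskip

\noindent{\bf Case I.} Suppose $2<\gamma<3$. Then (ii) holds by
\eqref{solH} and Theorem \ref{thm3}.
\medskip

\noindent{\bf Case II.} Suppose $\gamma>3$, that is, $\alpha>1$. Then
\eqref{final} forces $w_a=0$ for every $a$. Since $w$ is homogeneous
of positive degree, $w\equiv0$. So $u$ is a nonnegative harmonic
function which vanishes at the origin, and hence $u\equiv0$. This case
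does not occur.
\medskip

\noindent{\bf Case III.} Suppose $\gamma=3$, that is, $\alpha=1$. Let
\[
 \mathcal M=\Bigl\{g\in\cH:\ \cE(g)=\lambda(1)\int_Sg^2\Bigr\}.
\]
By Lemma \ref{lem51}, $\mathcal M$ is the null space of a nonnegative
quadratic form, so it is a linear space. If $g\in\mathcal M$ then
$|g|\in\mathcal M$. By \eqref{final}, every $u_{ij}$ belongs to
$\mathcal M$.

Let $D$ be a component of $S\cap\{u>0\}$. It does not meet $\supp\nu$,
so $C_0^\infty(D)\subset\cH$, and every $g\in\mathcal M$ satisfies
\begin{equation}\label{eig}
 \Delta_Sg+\lambda(1)g=0\quad\text{in }D .
\end{equation}
The same is true of $|g|$. By the strong maximum principle, $g$ either
vanishes identically in $D$ or has no zero in $D$. Applying this to
linear combinations, we see that the restrictions to $D$ of the
elements of $\mathcal M$ form a space of dimension at most one.

Let $\widehat D$ be the open cone over $D$. In $\widehat D$, Euler's
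identity gives $x\cdot D^2u\,x=6u>0$. Therefore
\[
 D^2u=g\,M\quad\text{in }\widehat D,
\]
where $M\ne0$ is a constant symmetric matrix, and $g$ is homogeneous
of degree one and has no zero in $\widehat D$. By \eqref{eig}, $g$ is
harmonic there. Also $\nabla g\ne0$, because $x\cdot\nabla g=g$.

The symmetry of the third derivatives of $u$ gives
$M_{ij}g_l=M_{il}g_j$. So every row of $M$ is parallel to $\nabla g$.
After a rotation, and after multiplying $g$ by a constant, we may thus
assume that $M=e_1\otimes e_1$ and $g_j=0$ for $j>1$. Then
$g_{11}=\Delta g=0$, so $g=6cx_1$ for a constant $c\ne0$. Euler's
identity now yields
\[
 u=cx_1^3\quad\text{in }\widehat D .
\]
It follows that $D$ lies in the open hemisphere $S\cap\{cx_1>0\}$.
Since $u$ vanishes on $\partial D$, the set $D$ has no boundary point
in this hemisphere, and so it equals the hemisphere.

We have shown that each component of $S\cap\{u>0\}$ is an open
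hemisphere, over which $u$ is a multiple of the cube of the
corresponding linear function. Two disjoint open hemispheres are
opposite. Hence (iii) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $u^{(r)}$ denote the left side of \eqref{blow}. Then
$u^{(r)}\ge0$ and
\[
 \Delta^2u^{(r)}=\mu_r-\frac{r^4}{\rho(r)}(\Delta^2\varphi)(z+rx),
\]
where $\mu_r\ge0$ is supported in $\{u^{(r)}=0\}$. The last term tends
to zero locally uniformly. On each compact subset of $\{u_0>0\}$ we
have $u^{(r)}>0$ for small $r$. Hence $u_0$ solves \eqref{zero}.

Fix $x_0$ with $u_0(x_0)>0$. For $t>0$,
\[
 u^{(r)}(tx)=\frac{\rho(tr)}{\rho(r)}\,u^{(tr)}(x).
\]
Taking $x=x_0$ shows that $\rho(tr)/\rho(r)$ converges as $r\to0^+$ to
$\sigma(t)=u_0(tx_0)/u_0(x_0)$. Hence $u_0(tx)=\sigma(t)u_0(x)$ for all
$x$. The function $\sigma$ is continuous and multiplicative, with
$\sigma(1)=1$, and $\sigma(t)\to0$ as $t\to0^+$ because $u_0(0)=0$. So
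$\sigma(t)=t^\gamma$ for some $\gamma>0$, and Theorem \ref{thm1}
applies.
\end{proof}

\end{document}
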